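\documentclass[a4paper,12pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Es}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tW}{\widetilde W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Suitable weak solutions with transport noise]{Existence and partial
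regularity of martingale and stationary suitable weak solutions for a
Navier-Stokes system with rough transport and multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76D05; Secondary 35R60, 35B65}
\keywords{Navier-Stokes equations, suitable weak solutions, transport noise,
partial regularity, stationary solutions}
\begin{abstract}
Martingale and stationary suitable weak solutions are constructed for the 3D
Navier-Stokes equations driven by a transport noise, with coefficients of any
positive H\"older regularity, and by a nonlinear multiplicative noise. Every
suitable weak solution is shown to obey the theorem of Caffarelli, Kohn and
Nirenberg: almost surely its interior singular set has zero one-dimensional
parabolic Hausdorff measure. The same holds for larger gauges, such as
$r\log(1/r)$.
\end{abstract}
\maketitle

\section{Introduction}
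A weak solution of the Navier-Stokes system is suitable if it creates no energy
in any region of space-time. The notion goes back to Scheffer \cite{Sch} and to
Caffarelli, Kohn and Nirenberg \cite{CKN}, who used it to prove that the
singular set has zero one-dimensional parabolic Hausdorff measure. Choe and
Lewis \cite{ChLe} enlarged the gauge by a small power of the logarithm. Lei and
Ren \cite{LeRe} reached $r|\log r|$, and remarked that a further factor
$\log\log|\log r|$ is allowed.

For an additive noise on a smooth bounded domain, martingale and stationary
suitable weak solutions were constructed by Romito \cite{Rom}, and the theorem
of \cite{CKN} was proved for them by Flandoli and Romito \cite{FlRo}. Both
papers remove the noise by subtracting the solution of a Stokes problem. Less is
known when the noise depends on the velocity. Chen and Dong \cite{ChDo}
constructed suitable weak solutions with multiplicative noise, by means of a
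local energy inequality containing martingale terms. For rough transport noise
on the torus, Agresti \cite{Agr} recently proved that a probabilistically
defined set of singular \emph{times} of Leray-Hopf solutions has dimension at
most $1/2$. To our knowledge there is no bound on the singular set in
space-time for such noises.

In this paper the noise is the sum of a transport term, whose coefficients are
H\"older continuous of any positive order, and of a nonlinear term with linear
growth. We prove that martingale and stationary suitable weak solutions exist,
on any bounded open set and on the torus (Theorems \ref{thmar} and
\ref{thstat}). Our main result, Theorem \ref{thckn}, is that every suitable weak
solution satisfies the theorem of \cite{CKN}, for a class of gauges containing
those of \cite{LeRe}. As in \cite{CKN} and \cite{FlRo}, only interior points are
considered; regularity at a solid boundary is left open.

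Transport noise has the same scaling as the viscosity, so it does not become
small at small scales. We freeze its coefficients at a point and remove the
frozen part by a Brownian translation. The position of a singular point depends
on the future of the noise, so the estimates are first proved in a countable
family of adapted moving cylinders. The martingales then cost a logarithmic
factor, which the H\"older continuity of the coefficients absorbs. Finally we
return to ordinary cylinders. A Brownian path may be too fast at a given scale,
but it is never too fast on average over the scales, and our regularity
criterion only involves such an average.

Several tools come from earlier work. Suitability is expressed through the
energy defect of Duchon and Robert \cite{DuRo}, as in \cite{CLM}; see
\cite{ChDo} for the stochastic case. The pressure is eliminated by a localised
Biot-Savart operator, as in Kwon \cite{Kwo} and Vasseur and Yang \cite{VaYa};
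see also Wolf \cite{Wol}. Cylinders that follow a trajectory are used in
\cite{VaYa}. The idea of gaining a logarithm through the $L^{9/5}$ norm of the
gradient is due to \cite{ChLe} and \cite{LeRe}. Lemma \ref{lemosc} is in the
spirit of the square root law of Krylov \cite{Kry}, and the compactness method
is that of Flandoli and Gatarek \cite{FlGa}.

\subsection{Notations}
The set $D$ is either a bounded open subset of $\R^3$, with arbitrary boundary,
or the three dimensional torus. The spaces $H$ and $V$ are the closures, in
$L^2$ and in $H^1$, of the smooth divergence free fields with compact support in
$D$ (with zero mean, on the torus). The inclusions $V\subset H\subset V'$ are
compact. We write $\cP$ for the orthogonal projection of $L^2(D)$ onto $H$,
$P_n$ for the projection onto the first $n$ eigenfunctions of the Stokes
operator, and $P_\infty=\cP$. Fields orthogonal to $H$ are curl free.

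The symbol $\la\cdot,\cdot\ra$ is the $L^2$ product or a duality,
$\|\cdot\|_m$ is the $L^m$ norm in space, and $|\cdot|$ is the pointwise
Euclidean or $\ell^2$ norm. We use $(a\otimes b)_{ij}=a_ib_j$,
$(\nabla v)_{ij}=\partial_jv_i$ and $(\Div F)_i=\sum_j\partial_jF_{ij}$. The
sign $\equiv$ denotes equality against smooth divergence free fields with
compact support. A \emph{ball in $D$} is a Euclidean ball whose closure lies in
$D$. Given an even mollifier $\varrho\ge0$ supported in the unit ball of $\R^3$,
we set $v_\e=v*\varrho_\e$. For $z=(t_0,x_0)$ let
$$
Q_r(z)=(t_0-r^2,t_0+r^2)\times B_r(x_0).
$$
The parabolic Hausdorff measure $\cH^h$ with gauge $h$ is defined by the sums
$\sum h(r_i)$ over coverings by cylinders $Q_{r_i}(z_i)$.

\section{Definitions and main results}
We study the system
\begin{equation}\label{NS}
\begin{aligned}
du+(u\cdot\nabla u-\Delta u-f)\,dt+\nabla dP
&=\sum_k(\sigma_k\cdot\nabla u+\mu_ku)\circ dW^k\\
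&\quad+\sum_kg_k(u)\,d\tW^k,
\end{aligned}
\end{equation}
with $\Div u=0$ and $u=0$ on $\partial D$. Here $W^k$, $\tW^k$, $k\ge1$, are
independent Brownian motions. The first sum is in the sense of Stratonovich and
the second in the sense of It\^o.

\subsection{Assumptions on the data}
The following is assumed throughout.
\begin{enumerate}
\item[(A1)] The map $\sigma=(\sigma_k):\R^3\to\ell^2(\R^3)$ is bounded and
H\"older continuous of exponent $\gamma\in(0,1]$ (and periodic, on the torus),
and $\Div\sigma_k=0$ in $D$. The matrices $\mu=(\mu_k)$ belong to
$L^\infty(D;\ell^2)$.
\item[(A2)] The map $g=(g_k):H\to L^2(D;\ell^2(\R^3))$ is continuous. There are
$q\in[2,\infty]$ and $C_g$ such that, for every $v\in H$,
$$
|g(v)|\le C_g|v|+b_v\quad\text{a.e. in }D,\qquad
\text{with}\quad\|b_v\|_q\le C_g(1+\|v\|_2).
$$
\item[(A3)] The force $f$ is deterministic and, for some $p\in[2,\infty]$,
belongs to $L^p((0,T)\times D)$ for all $T$.
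\end{enumerate}
We set
$$
\alpha_0=\min\Bigl\{\gamma,\ 1-\frac3q,\ 2-\frac5p\Bigr\}\ge-\frac12 .
$$

\begin{remark}
Assumption (A1) covers Kraichnan noise of any roughness ($\mu=0$) and Lie
transport ($\sigma$ Lipschitz, $\mu_k=(\nabla\sigma_k)^\top$). Every continuous
$g$ with linear growth satisfies (A2) with $q=2$. In particular any Brownian
motion with values in $H$ is allowed as an additive noise.
\end{remark}

\subsection{Martingale suitable weak solutions}
For $v\in V$ put
$$
L_kv=\cP(\sigma_k\cdot\nabla v+\mu_kv),\qquad
L_k^*v=\cP(-\sigma_k\cdot\nabla v+\mu_k^\top v).
$$
Then $\la L_kv,w\ra=\la v,L_k^*w\ra$ for $v,w\in V$, and the Stratonovich
correction in \eqref{NS} is $\frac12\sum_kL_k^2u\in V'$.

\begin{definition}\label{defmar}
A martingale solution consists of a stochastic basis, independent Brownian
motions $W^k$, $\tW^k$ on it, and an adapted process $u$ with the following
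properties. Its paths are weakly continuous in $H$ and belong to $L^2(0,T;V)$
for all $T$, and for every $\varphi\in V$
\begin{align*}
d\la u,\varphi\ra
&=\Bigl(\la u\otimes u-\nabla u,\nabla\varphi\ra+\la f,\varphi\ra
 +\frac12\sum_k\la L_ku,L_k^*\varphi\ra\Bigr)dt\\
&\quad+\sum_k\la L_ku,\varphi\ra\,dW^k+\sum_k\la g_k(u),\varphi\ra\,d\tW^k .
\end{align*}
\end{definition}

Consider the Reynolds stress and the energy flux at scale $\e$,
$$
\tau_\e=(u\otimes u)_\e-u_\e\otimes u_\e,\qquad \Pi_\e=-\tau_\e:\nabla u_\e .
$$

\begin{theorem}\label{thflux}
Let $u$ be a martingale solution and let $\phi\in C_c^\infty((0,\infty)\times D)$.
\begin{enumerate}
\item[(i)] The limit $\cD(\phi)=\lim_{\e\to0}\iint\phi\,\Pi_\e$ exists in
probability and does not depend on the mollifier.
\item[(ii)] Suppose that $u=v+\mathsf z$, where
$\mathsf z\in L^\infty(0,T;L^4)\cap L^2(0,T;V)$ for all $T$, and that
$\partial_tv+u\cdot\nabla u+\nabla\pi=\Delta v$ with
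$\pi\in L^{5/3}_{\rm loc}$. Then
\begin{align*}
2\cD(\phi)=\iint\Bigl(&|v|^2(\partial_t\phi+\Delta\phi)-2\phi|\nabla v|^2
+2\pi\,v\cdot\nabla\phi\\
&+(|v|^2+2v\cdot\mathsf z)\,u\cdot\nabla\phi
+2\phi\,\mathsf z\cdot(u\cdot\nabla v)\Bigr).
\end{align*}
\end{enumerate}
\end{theorem}

\begin{definition}\label{defsws}
A martingale solution is a martingale suitable weak solution if
$\cD(\phi)\ge0$ almost surely, for every nonnegative
$\phi\in C_c^\infty((0,\infty)\times D)$.
\end{definition}

By part (ii), with $\mathsf z$ the solution of the Stokes problem, this
condition is exactly the local energy inequality of \cite{Rom} in the setting of
that paper. Without noise it is the inequality of \cite{CKN}. To state the
global energy inequality, let
$$
\mathcal R(v)=\sum_k\la L_kv,(\mu_k+\mu_k^\top)v\ra+\sum_k\|\cP g_k(v)\|_2^2 .
$$

\begin{theorem}\label{thmar}
For every $u_0\in H$ there is a martingale suitable weak solution with
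$u(0)=u_0$. For every $T$ it satisfies
\begin{equation}\label{moment}
\Es\Bigl[\sup_{[0,T]}\|u\|_2^2+\int_0^T\|\nabla u\|_2^2\,dt\Bigr]
\le C_T\bigl(1+\Es\|u(0)\|_2^2\bigr).
\end{equation}
Almost surely, for $s=0$ and for almost every $s>0$, and for all $t\ge s$,
\begin{equation}\label{energy}
\begin{aligned}
\|u(t)\|_2^2+2\int_s^t\|\nabla u\|_2^2
&\le\|u(s)\|_2^2+\int_s^t\bigl(2\la f,u\ra+\mathcal R(u)\bigr)\\
&\quad+2\sum_k\int_s^t\bigl(\la\mu_ku,u\ra\,dW^k+\la g_k(u),u\ra\,d\tW^k\bigr).
\end{aligned}
\end{equation}
\end{theorem}

\subsection{Partial regularity}
\begin{definition}\label{defreg}
A point of $(0,\infty)\times D$ is regular for a path $u$ if it has a
neighbourhood $I\times B$, with $B$ a ball in $D$, such that
$$
\sup_{t\in I}\ \sup_{B_r(x)\subset B}\ \inf_{c\in\R^3}\
r^{-3-2\alpha}\int_{B_r(x)}|u(t)-c|^2<\infty
\qquad\text{for every }\alpha<\alpha_0 .
$$
The remaining points form the singular set $\Sigma$, which is relatively closed.
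\end{definition}

If $q>3$ and $p>5/2$, then $\alpha_0>0$. In this case Campanato's theorem and
weak continuity show that, near a regular point, $u$ is bounded, jointly
continuous, and $\alpha$-H\"older in space for every $\alpha<\alpha_0$. So
$\Sigma$ contains the usual singular set. For rougher data the definition gives
a Morrey bound, which is subcritical because $\alpha_0>-1$.

Extending $\nabla u$ by zero outside $(0,\infty)\times D$, define
$$
e(z,r)=r^{-7/5}\iint_{Q_r(z)}|\nabla u|^{9/5}.
$$

\begin{theorem}\label{thckn}
There is $\e_*>0$, depending only on $\gamma$ and $\|\sigma\|_\infty$, such that
every martingale suitable weak solution has almost surely the following
properties.
\begin{enumerate}
\item[(i)] Every point $z\in(0,\infty)\times D$ with
\begin{equation}\label{crit}
\liminf_{N\to\infty}\frac1N\sum_{m=1}^Ne(z,2^{-m})<\e_*
\end{equation}
is regular.
\item[(ii)] $\cH^h(\Sigma)=0$ for every continuous increasing function $h$,
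defined near $0$, such that $h(0)=0$, $h(r)/r$ is nonincreasing and
$$
\int_0\frac{dr}{h(r)}=\infty .
$$
\end{enumerate}
\end{theorem}

\begin{remark}
Admissible gauges are $r$, $r|\log r|$, $r|\log r|\log|\log r|$, and so on. By
H\"older's inequality, \eqref{crit} holds if
$\limsup_{r\to0}r^{-1}\iint_{Q_r(z)}|\nabla u|^2$ is small, which is the
criterion of \cite{CKN}. The noise is not required to be small. Part (ii) also
bounds the projection of $\Sigma$ on the time axis, whose dimension is at most
$1/2$. This is a statement on the paths of suitable solutions, whereas
\cite{Agr} treats a different notion of singular time, for Leray-Hopf solutions.
\end{remark}

\subsection{Stationary solutions}
Solutions are regarded as random elements $(u,W,\tW)$ of the Polish space
$$
\mathcal X=\bigl(C([0,\infty);V')\cap L^2_{\rm loc}([0,\infty);H)\bigr)
\times C([0,\infty);\R^{\mathbb N})^2 .
$$
The time shift $\Theta_t$ maps $u$ to $u(t+\cdot)$ and $W$ to $W_{t+\cdot}-W_t$,
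and likewise for $\tW$. It is continuous on $\mathcal X$. A solution is
stationary if its law is invariant under every $\Theta_t$, $t\ge0$.

\begin{theorem}\label{thstat}
Let $f$ be independent of time, and suppose that for some $\delta>0$ and $C$
\begin{equation}\label{diss}
\mathcal R(v)\le(2-\delta)\|\nabla v\|_2^2+C,\qquad v\in V.
\end{equation}
Then there is a stationary martingale suitable weak solution with finite mean
dissipation rate, that is $\Es\int_s^t\|\nabla u\|_2^2=c\,(t-s)$ with
$c<\infty$. Moreover, for any stationary martingale suitable weak solution and
any given $t>0$, almost surely no point of $\{t\}\times D$ is singular.
\end{theorem}

Condition \eqref{diss} holds, for every $\sigma$, if $\mu=0$ and $g$ is
sublinear. For additive noise the last claim is due to \cite{FlRo}.

\section{The proof of Theorem \ref{thflux}}
From now on we write $G_k=L_ku$ and $g_k=g_k(u)$. Both sequences belong almost
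surely to $L^2((0,T)\times D;\ell^2)$. The equation gives
\begin{equation}\label{local}
\begin{aligned}
du&\equiv\Bigl[\Div\Bigl(\nabla u-u\otimes u+\frac12\sum_kG_k\otimes\sigma_k\Bigr)
+f+\frac12\sum_k\mu_kG_k\Bigr]dt\\
&\quad+\sum_kG_k\,dW^k+\sum_kg_k\,d\tW^k .
\end{aligned}
\end{equation}

Let $B$ be a ball in $D$, let $\chi\in C_c^\infty(B)$ and let
$\cN=(-\Delta)^{-1}$ on $\R^3$. For fields $v$ on $B$ and $w$ on $\R^3$ define
the mutually adjoint operators
$$
\cT v=\curl\cN(\chi\curl v),\qquad \cT^*w=\curl(\chi\,\cN\curl w).
$$
Their values are divergence free. The operator $\cT$ vanishes on curl free
fields and only sees $v$ on $\supp\chi$, while $\cT^*w$ is supported in
$\supp\chi$. From $\chi\curl v=\curl(\chi v)-\nabla\chi\times v$ and
$\curl\cN\curl=I+\nabla\cN\Div$ we get, for divergence free $v$ and any $w$,
\begin{equation}\label{TS}
\begin{aligned}
\cT v&=\chi v+S_1v,& S_1v&=\nabla\cN(\nabla\chi\cdot v)-\curl\cN(\nabla\chi\times v),\\
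\cT^*w&=\chi w+\chi\nabla\cN\Div w+S_2w,\quad& S_2w&=\nabla\chi\times\cN\curl w .
\end{aligned}
\end{equation}
Let $\frac32<m<3$ and $j=0,1$. By the Calder\'on-Zygmund and
Hardy-Littlewood-Sobolev inequalities, $\cT$ and $\cT^*$ are bounded in
$W^{j,m}$, and $S_1$, $S_2$ are bounded from $W^{j,m}$ to $W^{j+1,m}$. The field
$S_1v$ is harmonic outside $\supp\nabla\chi$.

Given a ball $B'$ in $D$, choose $B$ and $\chi$ with $\chi=1$ on $B'$. For
$\phi\in C_c^\infty(B')$ set $K=\cT^*\phi\,\cT$. This operator is symmetric and
bounded on $L^2(D)$, takes values in $H$, vanishes on $H^\perp$ and is bounded
on $V$. For divergence free $v$, \eqref{TS} gives $Kv=\phi v+S_\phi v$, where
$$
S_\phi v=\phi S_1v+\chi\nabla\cN(\cT v\cdot\nabla\phi)+S_2(\phi\cT v).
$$
Thus $S_\phi v$ is supported in $\supp\chi$, and
$\|S_\phi v\|_{H^{j+1}}\le C\|\phi\|_{C^2}\|v\|_{H^j(B)}$ for $j=0,1$. In
particular
\begin{equation}\label{S3}
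\|\nabla S_\phi v\|_3\le C\|\phi\|_{C^2}\|v\|_{L^2(B)}^{1/2}\|v\|_{H^1(B)}^{1/2}.
\end{equation}
Hence, if a sequence of divergence free fields $v^i$ is bounded in
$L^\infty(L^2)\cap L^2(H^1)$ and converges in $L^2$ of space-time, then $v^i$
and $\nabla S_\phi v^i$ converge in $L^3$ of space-time.

We also need an identity for the cubic term. For a constant vector $c$ and
$a=u_\e-c$, an integration by parts gives
\begin{equation}\label{cubic}
\la(u\otimes u)_\e,\nabla(\phi a)\ra
=-\int\phi\,\Pi_\e+\la\tau_\e,a\otimes\nabla\phi\ra
+\frac12\int|a|^2u_\e\cdot\nabla\phi .
\end{equation}
Notice that $\tau_\e\to0$ in $L^{3/2}((0,T)\times B)$. Finally, put
$C_k=KL_k+L_k^*K$ and
\begin{align*}
\Lambda(u)&=-\la\nabla u,\nabla Ku\ra+\la f,Ku\ra
+\frac12\sum_k\bigl(\la L_ku,C_ku\ra+\la Kg_k(u),g_k(u)\ra\bigr),\\
\mathcal B(v,u)&=\frac12\int|u|^2v\cdot\nabla\phi+\la u\otimes v,\nabla S_\phi u\ra .
\end{align*}

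\begin{lemma}\label{lemJ}
The processes $J_\e(t)=\int_0^t\Pi_\e\,ds$ converge in probability in
$L^2(0,T;H^{-4}(B'))$ to the progressively measurable process $J$ given by
\begin{equation}\label{J}
\begin{aligned}
\la J(t),\phi\ra
&=\tfrac12\la Ku(0),u(0)\ra-\tfrac12\la Ku(t),u(t)\ra
+\int_0^t\bigl(\Lambda(u)+\mathcal B(u,u)\bigr)ds\\
&\quad+\sum_k\int_0^t\bigl(\la L_ku,Ku\ra\,dW^k+\la g_k,Ku\ra\,d\tW^k\bigr).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
For small $\e$ the fields $(\cT^*w)_\e$ are admissible test functions in
\eqref{local}. So $\cT u_\e$ is an It\^o process in $L^2(\R^3)$, and we can apply
It\^o's formula to $\frac12\int\phi|\cT u_\e|^2=\frac12\la Ku_\e,u_\e\ra$. By
\eqref{cubic} with $c=0$, the cubic term is
$$
-\int\phi\,\Pi_\e+\la\tau_\e,u_\e\otimes\nabla\phi\ra
+\frac12\int|u_\e|^2u_\e\cdot\nabla\phi+\la(u\otimes u)_\e,\nabla S_\phi u_\e\ra .
$$
By \eqref{S3}, the sum of the last three terms converges to $\mathcal B(u,u)$ in
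$L^1(0,T)$, uniformly for $\|\phi\|_{C^2}\le1$.

Every other term is a bilinear form, of norm at most $C\|\phi\|_{C^2}$,
evaluated at the mollifications of two of
$$
u,\quad\nabla u,\quad f,\quad G,\quad g,\quad
\textstyle\sum_kG_k\otimes\sigma_k,\quad\sum_k\mu_kG_k .
$$
These mollifications converge in $L^2((0,T)\times B)$. Moreover
$u_\e(t)\to u(t)$ in $L^2(B)$ for every $t$, with a bound uniform in $t$. Since
$H^4_0(B')\subset C^2$, the remaining drift converges in $L^1(0,T;H^{-4})$, the
stochastic integrands converge in $L^2(0,T;\ell^2(H^{-4}))$, and the endpoint
terms converge in $L^2(0,T;H^{-4})$. The limit is \eqref{J}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thflux}]
By a partition of unity we may assume that $\phi$ is supported in
$(0,T)\times B'$. Then (i) follows from the lemma, with
$\cD(\phi)=-\int\la J,\partial_t\phi\ra\,dt$.

For (ii), mollify the equation of $v$ and multiply it by
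$2\phi v_\e=2\phi u_\e-2\phi\mathsf z_\e$. Use \eqref{cubic} for the product of
the nonlinear term with $\phi u_\e$. Its product with $\phi\mathsf z_\e$
converges, since $u\cdot\nabla u\in L^{8/7}(L^{4/3})$ and
$\mathsf z\in L^8(L^4)$. We obtain the claimed formula with
$|u|^2u\cdot\nabla\phi+2\phi\,\mathsf z\cdot(u\cdot\nabla u)$ in place of the
last two terms. It remains to use
$2\int\phi\,\mathsf z\cdot(u\cdot\nabla\mathsf z)=-\int|\mathsf z|^2u\cdot\nabla\phi$.
\end{proof}

The next lemma extends suitability to random test functions.

\begin{lemma}\label{lemrandom}
Let $u$ be suitable and $0<s<T$. Let $(\Phi_t)_{t\in[s,T]}$ be an It\^o process
in $H^4_0(B')$, with bounded drift and diffusion coefficients, such that
$\Phi_s=0$ and $0\le\Phi_t\in C_c^\infty(B')$. Then
$t\mapsto\int_s^t\int\Phi\,\Pi_\e$ converges in probability in $L^2(s,T)$ to a
nonnegative process.
\end{lemma}
\begin{proof}
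For a progressively measurable $I$ with paths in $L^2(s,T;H^{-4})$, let
$$
\mathcal I[I](t)=\la I(t),\Phi_t\ra-\int_s^t\la I,d\Phi\ra .
$$
The map $\mathcal I$ is continuous, with values in $L^2(s,T)$, for convergence
in probability. If $I$ is absolutely continuous in time, the product rule gives
$\mathcal I[I](t)=\int_s^t\la\partial_tI,\Phi\ra$. So the processes in the
statement are $\mathcal I[J_\e]$, and they converge to $\mathcal I[J]$.

By suitability and separability, $\partial_tJ$ is almost surely a nonnegative
distribution. Let $J^\delta$ be the convolution of $J$ in time with a mollifier
supported in $(0,\delta)$, where $\delta<s$. Then $J^\delta$ is adapted and
$\partial_tJ^\delta\ge0$ on $[s,T]$, so $\mathcal I[J^\delta]\ge0$. Let
$\delta\to0$.
\end{proof}

\section{The proof of Theorem \ref{thckn}}
Let $u$ be a martingale suitable weak solution. Fix a compact set
$\cK\subset(0,T)\times D$; countably many such sets will suffice. In this
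section $C$ is a deterministic constant that depends only on $\gamma$ and
$\|\sigma\|_\infty$, and $C_\theta$ may also depend on a parameter $\theta$. The
finite random constants $C_\omega$ may depend on everything except the point
$z\in\cK$ and the radius $r$. The words \emph{for small $r$} refer to a positive
random threshold that does not depend on $z\in\cK$.

\subsection{Moving cylinders}
Let $\beta_t(x)=\sum_k\sigma_k(x)W^k_t$ for $t\ge0$, and $\beta_t=0$ for $t<0$.
We apply Kolmogorov's criterion to this Gaussian process, with values in
$W^{3\gamma/4,m}_{\rm loc}$ and $m$ large. It gives a version such that, for
every $\delta\in(0,1)$ and locally uniformly in all variables,
\begin{equation}\label{beta}
\begin{aligned}
|\beta_t(x)-\beta_s(x)|&\le C_\omega|t-s|^{\frac{1-\delta}2},\\
|\beta_t(x)-\beta_s(x)-\beta_t(y)+\beta_s(y)|
&\le C_\omega|t-s|^{\frac{1-\delta}2}|x-y|^{\frac\gamma2}.
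\end{aligned}
\end{equation}
For $z=(t_0,x_0)$ define
$$
\xi_z(t)=x_0-\beta_t(x_0)+\beta_{t_0}(x_0),\qquad
\cQ_r(z)=\{|t-t_0|<r^2,\ |x-\xi_z(t)|<r\}.
$$
For small $r$ this set lies in $(0,T)\times D$. We attach to it the quantities
\begin{gather*}
A=\frac1r\sup_{|t-t_0|<r^2}\inf_c\int_{B_r(\xi_z(t))}|u-c|^2,\qquad
M=\frac1r\sup_{|t-t_0|<r^2}\int_{B_r(\xi_z(t))}|u|^2,\\
E=\frac1r\iint_{\cQ_r(z)}|\nabla u|^2,\qquad
\Gamma=\frac1r\iint_{\cQ_r(z)}|G|^2,\qquad
\tilde e=r^{-7/5}\iint_{\cQ_r(z)}|\nabla u|^{9/5},
\end{gather*}
and we set $X=A+E$ and $Y=M+\Gamma$. They are functions of $(z,r)$, and $z$ is
often omitted. Observe that $\tilde e\le CE^{9/10}$, and that $rX$ and $rY$ are
monotone with respect to inclusion of cylinders.

\begin{proposition}\label{propdecay}
Let $0<\gamma'<\gamma$ and $\alpha<\alpha_0$. Almost surely, for all small
$r=2^{-n}$, all $z\in\cK$ and all $\theta\in(0,\frac18]$,
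\begin{align}
X(\theta r)&\le C\theta^4X(r)+\frac C\theta\Bigl(M(r)^{3/5}\tilde e(r)
+r^{2\gamma'}(X+Y)(r)+r^{2+2\alpha}\Bigr),\label{decX}\\
Y(\theta r)&\le C\theta^2Y(r)+\frac C\theta\Bigl(X(r)+r^{2\gamma'}Y(r)\Bigr).\label{decY}
\end{align}
\end{proposition}

\begin{proof}
We begin with \eqref{decY}. Subtracting from $u$ its mean on the larger ball
gives $M(\theta r)\le2\theta^2M(r)+2\theta^{-1}A(r)$. Next, fix $t$ and write
$B_r=B_r(\xi_z(t))$. Let $G_k'$ be the Leray projection in $\R^3$ of
$1_{B_r}(\sigma_k\cdot\nabla u+\mu_ku)$. Then $G_k-G_k'$ is divergence free and
curl free in $B_r$, hence harmonic. Therefore
$$
\int_{B_{\theta r}}|G|^2\le C\theta^3\int_{B_r}|G|^2
+C\int_{B_r}\bigl(|\nabla u|^2+|\mu|^2|u|^2\bigr).
$$
Integration in time proves \eqref{decY}. The proof of \eqref{decX} takes five
steps.

\medskip\noindent\emph{Step 1: an adapted moving frame.}
Let $\cK'$ be the $d$-neighbourhood of the spatial projection of $\cK$, where
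$d>0$ is so small that $B_{4d}(y)$ is a ball in $D$ for all $y\in\cK'$. Consider
the triples $(r,s,y)$ with
$$
r=2^{-n}\le d,\qquad s\in r^3\mathbb Z\cap(0,T),\qquad y\in r^2\mathbb Z^3\cap\cK'.
$$
For each $n$ there are $O(2^{9n})$ of them. Fix one. Let $\tau$ be the first
time $t\ge s$ at which $|\beta_t(y)-\beta_s(y)|=d$, and put
$$
\xi(t)=y-\beta_{t\wedge\tau}(y)+\beta_s(y),\qquad
\bar\sigma_k=\sigma_k(y)1_{\{t\le\tau\}},\qquad \hat\sigma_k=\sigma_k-\bar\sigma_k .
$$
Test \eqref{local} with $\varphi(\cdot-\xi(t))$, using It\^o's product rule.
In the resulting equation for $u(t,\xi(t)+x)$, the coefficient of $dW^k$ is
$$
G_k-\bar\sigma_k\cdot\nabla u\equiv R_k:=\hat\sigma_k\cdot\nabla u+\mu_ku .
$$
The term $\frac12\Div(G_k\otimes\sigma_k)$ in the drift is replaced by
\begin{multline*}
\tfrac12\Div(G_k\otimes\sigma_k)+\tfrac12(\bar\sigma_k\cdot\nabla)^2u
-\bar\sigma_k\cdot\nabla G_k\\
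=\tfrac12\Div(G_k\otimes\hat\sigma_k)
-\tfrac12\bar\sigma_k\cdot\nabla(G_k-\bar\sigma_k\cdot\nabla u)
\equiv\tfrac12\Div(G_k\otimes\hat\sigma_k-R_k\otimes\bar\sigma_k).
\end{multline*}
Here we used that $\bar\sigma_k$ is constant in space, so that
$\bar\sigma_k\cdot\nabla$ preserves curl free fields.

Now rescale. Let $B=B_{3/4}(0)$. For $(t,x)\in[0,1]\times B$ define
\begin{gather*}
U=ru,\qquad
\mathsf F=\frac{r^2}2\sum_k(G_k\otimes\hat\sigma_k-R_k\otimes\bar\sigma_k),\\
\mathsf f=r^3\Bigl(f+\frac12\sum_k\mu_kG_k\Bigr),\qquad
\mathsf R=r^2\bigl((R_k),(g_k)\bigr),
\end{gather*}
where the right hand sides are evaluated at $(s+r^2t,\ \xi(s+r^2t)+rx)$. If
$(Z^j)$ lists the rescaled Brownian motions, then
\begin{equation}\label{eqU}
dU\equiv\bigl[\Delta U+\Div(\mathsf F-U\otimes U)+\mathsf f\bigr]dt
+\sum_j\mathsf R_j\,dZ^j .
\end{equation}
Let $c(t)$ be the mean of $U(t)$ on $B$. With norms taken on $B$ and on
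$(0,1)\times B$, set
$$
\mathsf X=\sup_t\|U-c\|_2^2+\|\nabla U\|_{L^2}^2,\qquad
\mathsf M=\sup_t\|U\|_2^2,\qquad \mathsf e=\|\nabla U\|_{L^{9/5}}^{9/5}.
$$

\medskip\noindent\emph{Step 2: splitting off a smooth part.}
Define $\cT$ by means of a fixed $\chi\in C_c^\infty(B)$ with $\chi=1$ on
$B_{1/2}$. Fix a smooth $\eta:[0,1]\to[0,1]$ with $\eta(0)=0$ and $\eta=1$ on
$[\frac18,1]$. Let $\ell$ solve
$$
\partial_t\ell-\Delta\ell=\mathsf k:=\eta'\cT U+\eta(\cT\Delta U-\Delta\cT U)
\quad\text{in }(0,1)\times\R^3,\qquad \ell(0)=0,
$$
and put $w=\eta\cT U-\ell$. Both $\ell$ and $w$ are adapted and divergence free.
We have $\cT U=\cT(U-c)$ and
$$
\cT\Delta U-\Delta\cT U
=\curl\cN\Bigl(\Delta\chi\,\curl U-2\sum_i\partial_i(\partial_i\chi\,\curl U)\Bigr).
$$
So Poincar\'e's inequality and maximal regularity for the heat equation give,
for $m=\frac95$ and for $m=2$,
\begin{equation}\label{maxreg}
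\|\mathsf k\|_{L^m}+\|\ell\|_{L^m(W^{2,m})}+\|w\|_{L^m(W^{1,m})}
\le C\|\nabla U\|_{L^m}.
\end{equation}
In particular $\sup_t\|\ell\|_2\le C\|\nabla U\|_{L^2}$.

On $(\frac18,1]\times B_{1/2}$ we have $U-w=c-S_1(U-c)+\ell$. In this region
$S_1(U-c)$ and $\mathsf k$ are harmonic in space, and so $\Delta\ell$ solves the
heat equation. Interior estimates bound $|\Delta\ell|$ by $C\mathsf X^{1/2}$ on
$[\frac14,1]\times B_{3/8}$, and then yield
\begin{equation}\label{smooth}
|\nabla(U-w)|^2\le C\mathsf X\qquad\text{on }[\tfrac14,1]\times B_{1/4}.
\end{equation}

\medskip\noindent\emph{Step 3: the energy of $w$.}
Define $\ell^\e$ and $w^\e$ as above, starting from $U_\e$. For small $\e$ they
satisfy \eqref{maxreg} with the same right hand side. As $\e\to0$, we have
$w^\e\to w$ in $L^2(H^1)$, and also in $L^2(\R^3)$ at every time, boundedly. By
\eqref{eqU},
$$
dw^\e=\bigl[\Delta w^\e+\eta\cT\bigl(\Div(\mathsf F-U\otimes U)_\e+\mathsf f_\e\bigr)\bigr]dt
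+\eta\sum_j\cT(\mathsf R_j)_\e\,dZ^j,\qquad w^\e(0)=0 .
$$
Apply It\^o's formula to $\frac12\|w^\e\|_2^2$. The cubic term is
$\eta\la(U\otimes U)_\e,\nabla\cT^*w^\e\ra$. By \eqref{TS},
$$
\cT^*w^\e=\eta\chi^2(U_\e-c)+\zeta^\e,\qquad
\zeta^\e=\eta\chi S_1(U_\e-c)-\chi\ell^\e+S_2w^\e .
$$
The field $\zeta^\e$ is supported in $\supp\chi$. By \eqref{maxreg} and
Sobolev's inequality,
$\|\nabla\zeta^\e\|_{L^{9/5}(L^{9/2})}\le C\mathsf e^{5/9}$. Using \eqref{cubic}
and $\Div U_\e=0$, the cubic term becomes
\begin{multline*}
-\eta^2\int\chi^2\,\Pi_\e+\eta^2\la\tau_\e,(U_\e-c)\otimes\nabla\chi^2\ra\\
+\frac{\eta^2}2\int|U_\e-c|^2U_\e\cdot\nabla\chi^2
+\eta\la((U-c)\otimes U)_\e,\nabla\zeta^\e\ra ,
\end{multline*}
where $\Pi_\e$ and $\tau_\e$ now refer to $U$.

Consider the first term. Apply Lemma \ref{lemrandom} with $B'=B_{2d}(y)$ and
$$
\Phi_t(x)=\eta^2\Bigl(\frac{t-s}{r^2}\Bigr)\chi^2\Bigl(\frac{x-\xi(t)}r\Bigr).
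$$
It shows that, along a subsequence, the integral of this term over $(0,t)$ has
a nonpositive limit, almost surely and for almost every $t$. The second term
tends to zero in $L^1(0,1)$. For the last two terms, interpolation between $L^2$
and $L^{9/2}$ and the Sobolev-Poincar\'e inequality give
$$
\|U-c\|_4^2\le C\mathsf M^{1/10}\|\nabla U\|_{9/5}^{9/5},\qquad
\|U-c\|_{18/5}\le C\mathsf M^{1/10}\|\nabla U\|_{9/5}^{4/5}.
$$
Hence their time integrals are bounded by
$$
C\int_0^1\|U\|_2\bigl(\|U-c\|_4^2+\|U-c\|_{18/5}\|\nabla\zeta^\e\|_{9/2}\bigr)dt
\le C\mathsf M^{3/5}\mathsf e .
$$

Let $N=\sup_{t<1}\|w\|_2^2+\int_0^1\|\nabla w\|_2^2$. It is finite, and by weak
continuity the supremum is an essential supremum. In the limit, the terms with
$\mathsf F$ and $\mathsf f$ are at most
$C(\|\mathsf F\|_{L^2}+\|\mathsf f\|_{L^2})N^{1/2}$. The It\^o correction is at
most $C\|\mathsf R\|_{L^2}^2$. The stochastic integral converges in probability,
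uniformly in time, to
$\mathcal M_t=\sum_j\int_0^t\eta\la w,\cT\mathsf R_j\ra\,dZ^j$. So there is a
universal constant $C_1$ such that, almost surely,
\begin{equation}\label{Nbound}
N\le C\bigl(\mathsf M^{3/5}\mathsf e+\|\mathsf F\|_{L^2}^2+\|\mathsf f\|_{L^2}^2
+\|\mathsf R\|_{L^2}^2\bigr)+C_1\sup_{t\le1}\mathcal M_t,
\end{equation}
and the quadratic variation satisfies
$[\mathcal M]_1\le C_1N\|\mathsf R\|_{L^2}^2$.

\medskip\noindent\emph{Step 4: the martingale.}
For any $a>0$, the exponential martingale inequality shows that
$$
\sup_{t\le1}\mathcal M_t\le\frac a2[\mathcal M]_1+\frac{n^2}a
$$
outside an event of probability at most $\exp(-n^2)$. We use it with
$a=2^{-i}C_1^{-2}$, for all integers $|i|\le n^2$. Since
$\sum_n2^{9n}(2n^2+1)\exp(-n^2)<\infty$, almost surely these inequalities hold
for all triples and all $i$, once $n$ is large.

Suppose that $\|\mathsf R\|_{L^2}^2\le2^{n^2}$, and take the smallest
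$i\ge-n^2$ with $2^i\ge\|\mathsf R\|_{L^2}^2$. Then
$C_1\frac a2[\mathcal M]_1\le N/2$, and \eqref{Nbound} gives
\begin{equation}\label{Nfinal}
N\le C\Bigl(\mathsf M^{3/5}\mathsf e+\|\mathsf F\|_{L^2}^2+\|\mathsf f\|_{L^2}^2
+n^2\|\mathsf R\|_{L^2}^2+n^22^{-n^2}\Bigr).
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
The rest of the argument is path-wise. Choose $\delta>0$ with
$(1-\delta)(1+\frac\gamma2)>1$ and $\gamma(1-\delta)>\gamma'$. Given $z\in\cK$
and a small dyadic $r$, pick a triple with
$$
|s+\tfrac12r^2-t_0|\le r^3,\qquad |y-\xi_z(s)|\le r^2 .
$$
By \eqref{beta} we have $|y-x_0|\le C_\omega r^{1-\delta}$ and $\tau>s+r^2$, and
$$
|\xi(t)-\xi_z(t)|\le r^2+C_\omega r^{(1-\delta)(1+\gamma/2)}\le\frac r{16}
\qquad\text{for }t\in[s,s+r^2].
$$
Thus $[0,1]\times B$ corresponds to a subset of $\cQ_r(z)$. It follows that
$\mathsf X\le X(r)$, $\mathsf M\le M(r)$ and $\mathsf e\le\tilde e(r)$.

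On this subset $|\hat\sigma|\le C_\omega r^{\gamma(1-\delta)}$. By (A2), (A3)
and H\"older's inequality,
$$
\frac1r\iint_{\cQ_r(z)}|g|^2\le C_\omega\bigl(r^2M(r)+r^{4-6/q}\bigr),\qquad
r\iint_{\cQ_r(z)}|f|^2\le C_\omega r^{6-10/p}.
$$
Therefore
$$
\|\mathsf F\|_{L^2}^2+\|\mathsf f\|_{L^2}^2+\|\mathsf R\|_{L^2}^2
\le C_\omega\bigl(r^{2\gamma(1-\delta)}(X+Y)(r)+r^{2+2\alpha_0}\bigr).
$$
As $X+Y\le C_\omega/r$, this is below $2^{n^2}$ for small $r$. So
\eqref{Nfinal} applies, and for small $r$
$$
N\le C\bigl(M(r)^{3/5}\tilde e(r)+r^{2\gamma'}(X+Y)(r)+r^{2+2\alpha}\bigr).
$$

Finally, $\cQ_{\theta r}(z)$ corresponds to a subset of
$[\frac14,1)\times B_{1/4}$, of duration $2\theta^2$, whose time sections are
balls of radius $\theta$. Write $U=(U-w)+w$ and use \eqref{smooth}. This gives
$X(\theta r)\le C\theta^4\mathsf X+C\theta^{-1}N$, which proves \eqref{decX}.
\end{proof}

\subsection{The iteration}
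We work on an event of full probability on which Proposition \ref{propdecay}
holds for all rational $\gamma'$ and $\alpha$, and hence for all of them. For a
dyadic $\theta\le\frac18$ let $\Psi_\theta=X+\theta^3Y$. Add $\theta^3$ times
\eqref{decY} to \eqref{decX}. For small dyadic $r$, with a threshold that
depends on $\theta$ and $\alpha$, the terms containing $r^{2\gamma'}$ can be
absorbed. We get
\begin{equation}\label{decPsi}
\Psi_\theta(\theta r)\le C_0\theta^2\Psi_\theta(r)
+C_\theta\Psi_\theta(r)^{3/5}\tilde e(r)+C_\theta r^{2+2\alpha},
\end{equation}
where $C_0$ does not depend on $\theta$. The middle term is at most
$C_\theta\Psi_\theta(r)^{3/2}$. Fix a dyadic $\theta_0\le\frac18$ with
$C_0\theta_0^2\le\frac18$, and write $\Psi=\Psi_{\theta_0}$ and
$r_n=\theta_0^n$.

\begin{lemma}\label{lemeps}
There is $\e_1>0$, depending only on $\gamma$ and $\|\sigma\|_\infty$, such that
every interior point $z$ of $\cK$ with $\liminf_n\Psi(z,r_n)<\e_1$ is regular.
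\end{lemma}
\begin{proof}
Use \eqref{decPsi} with $\theta=\theta_0$ and $\alpha=-\frac34$. If $\e_1$ is
small, then for all $z'\in\cK$ and all small dyadic $r$
$$
\Psi(z',r)\le2\e_1\quad\Longrightarrow\quad
\Psi(z',\theta_0r)\le\tfrac14\Psi(z',r)+Cr^{1/2}.
$$
Choose $n$ with $\Psi(z,r_n)<\e_1$, so large that this implication holds for
$r\le r_n$ and that $Cr_n^{1/2}\le\e_1$. Since $\beta$ is continuous,
$\cQ_{r_n/2}(z')\subset\cQ_{r_n}(z)$ for all $z'$ in a neighbourhood
$\mathcal O\subset\cK$ of $z$. Hence $\Psi(z',r_n/2)\le2\e_1$. By induction and
monotonicity, $X+Y\to0$ as $r\to0$, uniformly on $\mathcal O$. All the
following estimates are uniform on $\mathcal O$.

Let $-1<b<\min\{0,\alpha_0\}$. For any $\theta$ and for small $r$, the middle
term of \eqref{decPsi} is now at most $\theta^2\Psi_\theta(r)$. Choose $\theta$
with $(C_0+1)\theta^2\le\frac12\theta^{2+2b}$, take $\alpha=b$ and iterate. This
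gives
\begin{equation}\label{morrey}
X(r)+Y(r)\le C_\omega r^{2+2b}.
\end{equation}

If $\alpha_0>0$, we need one more iteration. Let $0<\alpha<\gamma'<\alpha_0$ and
$b=\max\{\alpha-\gamma',-\frac12\}$. By \eqref{morrey} and Young's inequality,
$$
r^{2\gamma'}(X+Y)\le C_\omega r^{2+2\alpha},\qquad
M^{3/5}\tilde e\le\theta^5X+C_\theta M^6\le\theta^5X+C_\omega r^6 .
$$
So \eqref{decX} becomes $X(\theta r)\le C\theta^4X(r)+C_\omega r^{2+2\alpha}$.
As $\alpha<1$, we can choose $\theta$ with
$C\theta^4\le\frac12\theta^{2+2\alpha}$ and iterate.

In both cases $A(z',r)\le C_\omega r^{2+2\alpha}$ for every $\alpha<\alpha_0$,
all $z'\in\mathcal O$ and small $r$. For $z'=(t',x')$, the section of
$\cQ_r(z')$ at time $t'$ is $B_r(x')$. This is the bound of Definition
\ref{defreg} for small radii. For the other radii it follows from the
boundedness of $u$ in $H$.
\end{proof}

To compare moving and ordinary cylinders, define
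$$
\kappa_n(z)=1+\frac1{r_n}\sup_{|t-t_0|\le r_n^2}|\xi_z(t)-x_0|,
\qquad\text{so that}\qquad\cQ_{r_n}(z)\subset Q_{\kappa_nr_n}(z).
$$

\begin{lemma}\label{lemosc}
Almost surely,
$\displaystyle\limsup_{N\to\infty}\ \sup_{z\in\cK}\ \frac1N\sum_{n=1}^N\kappa_n(z)\le C$.
\end{lemma}
\begin{proof}
Fix $z$ and let $I_n=[t_0-r_n^2,t_0+r_n^2]$. By Brownian scaling the sum has
mean at most $CN$. As a function of $W$, it is Lipschitz in the Cameron-Martin
directions, with constant at most
$$
\|\sigma\|_\infty\Bigl\|\sum_{n\le N}r_n^{-1}1_{I_n}\Bigr\|_{L^2(\R)}
=\|\sigma\|_\infty\Bigl(2\sum_{n,m\le N}\theta_0^{|n-m|}\Bigr)^{1/2}\le C\sqrt N .
$$
By Gaussian concentration, the sum exceeds $(C+\lambda)N$ with probability at
most $\exp(-\lambda^2N/C)$.

Take a net of $\cK$ of Euclidean mesh $r_N^{3/\gamma}$, with
$O(\theta_0^{-12N/\gamma})$ points. Choose $\lambda$ large, depending only on
$\gamma$ and $\|\sigma\|_\infty$. By the Borel-Cantelli lemma, for large $N$ the
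sum is at most $(C+\lambda)N$ at all points of the net. By \eqref{beta}, the
functions $r_n\kappa_n$ are $\frac\gamma3$-H\"older in $z$, uniformly in $n$. So
moving $z$ to the nearest point of the net changes the sum by at most
$C_\omega\sum_{n\le N}r_N/r_n\le2C_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thckn}, part (i)]
Let $z$ be an interior point of $\cK$ that satisfies \eqref{crit}. Write
$\Psi_n=\Psi(z,r_n)$ and $\tilde e_n=\tilde e(z,r_n)$. By \eqref{decPsi} and
Young's inequality,
$\Psi_{n+1}\le\frac14\Psi_n+C\tilde e_n^{5/2}+Cr_n^{1/2}$ for all $n$ larger
than some $n_0$. Hence
$$
\Psi_{n+1}^{1/10}\le4^{-1/10}\Psi_n^{1/10}+C\tilde e_n^{1/4}+Cr_n^{1/20}.
$$
Summing over $n$, we find
\begin{equation}\label{cesaro}
\liminf_{n\to\infty}\Psi_n^{1/10}
\le C\liminf_{N\to\infty}\frac1N\sum_{n_0<n\le N}\tilde e_n^{1/4}.
\end{equation}

Since $\kappa_nr_n\to0$, we may assume that for each $n>n_0$ there is
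$m\in\{1,\dots,n\}$ with $r_{m+1}<\kappa_nr_n\le r_m$. For this $m$,
$$
\tilde e_n\le\Bigl(\frac{r_m}{r_n}\Bigr)^{7/5}e(z,r_m)
=\Bigl(\frac{r_m}{r_n}\Bigr)^{12/5}\theta_0^{n-m}e(z,r_m)
\le C\kappa_n^3\,\theta_0^{n-m}e(z,r_m).
$$
Thus $\sum_{n_0<n\le N}\kappa_n^{-3}\tilde e_n\le C\sum_{m\le N}e(z,r_m)$, and
H\"older's inequality gives
$$
\frac1N\sum_{n_0<n\le N}\tilde e_n^{1/4}
\le C\Bigl(\frac1N\sum_{n\le N}\kappa_n\Bigr)^{3/4}
\Bigl(\frac1N\sum_{m\le N}e(z,r_m)\Bigr)^{1/4}.
$$
The radii $r_m$ are the powers of a fixed dyadic number. So, by \eqref{crit}
and Lemma \ref{lemosc}, the right hand side of \eqref{cesaro} is at most
$C\e_*^{1/4}$. If $\e_*$ is small, Lemma \ref{lemeps} applies. The choice of
$\e_*$ does not depend on $\cK$.
\end{proof}

\subsection{The size of the singular set}
\begin{proof}[Proof of Theorem \ref{thckn}, part (ii)]
Fix a path for which (i) holds, and suppose that $\cH^h(\Sigma\cap\cK)>0$. By
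Frostman's lemma, the compact set $\Sigma\cap\cK$ carries a nonzero finite
measure $\nu$ such that $\nu(Q_r(z))\le h(r)$ for all $z$ and all small $r$.
(The proof by dyadic cubes in \cite[Theorem 8.8]{Mat} applies to parabolic boxes
and to the gauge $h$; see \cite{How} for general metric spaces.)

For large $m$ let $\rho_m=2^{-m}$ and $a_m=\rho_m/h(\rho_m)$. By the
assumptions on $h$, the sequence $a_m$ is nonincreasing and $\sum a_m=\infty$.
For $\delta>0$ set
$$
O_m=\{(t,x)\in(0,T)\times D:|\nabla u|>\delta\rho_m^{-2}\},\qquad
e_m(z)=\rho_m^{-7/5}\iint_{Q_{\rho_m}(z)\cap O_m}|\nabla u|^{9/5}.
$$
Then $e(z,\rho_m)\le e_m(z)+C\delta^{9/5}$ for $z\in\cK$. Fix $\delta$ with
$C\delta^{9/5}<\e_*$. On $O_m$ we have
$\rho_m^{-2/5}<(|\nabla u|/\delta)^{1/5}$. So Fubini's theorem and the summation
of a geometric series give
$$
\int\sum_ma_me_m\,d\nu
\le\sum_m\rho_m^{-2/5}\iint_{O_m}|\nabla u|^{9/5}
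\le C\delta^{-1/5}\int_0^T\|\nabla u\|_2^2\,dt<\infty .
$$
Hence $\sum a_me_m(z)<\infty$ for some $z\in\Sigma\cap\cK$. On the other hand,
by (i) there is $c>0$ such that $\sum_{m\le N}e_m(z)\ge cN$ for all large $N$.
Summation by parts then gives
$\sum_{m\le N}a_me_m(z)\ge c\sum_{m\le N}a_m-O(1)$, which tends to infinity.
This is a contradiction.
\end{proof}

\section{Proofs of the existence theorems}
For $n,m\in\mathbb N\cup\{\infty\}$ consider, for $P_mH$-valued processes, the
equation
\begin{equation}\label{approx}
\begin{aligned}
du&=P_m\Bigl[\Delta u-P_nu\cdot\nabla u+f+\frac12\sum_kL_k^2u\Bigr]dt\\
&\quad+\sum_kP_mL_ku\,dW^k+\sum_kP_mg_k(u)\,d\tW^k .
\end{aligned}
\tag*{$(E_{n,m})$}
\end{equation}
Solutions are understood as in Definition \ref{defmar}, so that
$(E_{\infty,\infty})$ is our original equation.

If $n<\infty$, then $\|P_nu\cdot\nabla u\|_{V'}\le C_n\|u\|_2\|\nabla u\|_2$,
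and the drift belongs to $L^2(0,T;V')$. So It\^o's formula for $\|u\|_2^2$
holds (see \cite[Theorem 4.2.5]{LiRo}, after localisation). Since
$L_k+L_k^*=\cP(\mu_k+\mu_k^\top)$, it gives \eqref{energy} for all $s\le t$.
Moreover $\mathcal R(v)\le\|\nabla v\|_2^2+C(1+\|v\|_2^2)$. The
Burkholder-Davis-Gundy inequality and Gronwall's lemma then give \eqref{moment},
uniformly in $n<\infty$ and $m$.

\subsection{Passing to the limit}
We use the following fact, \cite[Lemma 2.1]{DGT}. Let $W^i$ be cylindrical
Brownian motions, each with its own filtration, that converge in probability to
$W$. Let the corresponding predictable integrands converge in probability in
$L^2(0,T;\ell^2)$. Then the stochastic integrals converge in probability in
$L^2(0,T)$.

\begin{lemma}\label{lemcomp}
Let $u^i$ solve $(E_{n_i,m_i})$, where $n_i<\infty$,
$n_i\to n\in\mathbb N\cup\{\infty\}$, $m_i\to\infty$ and
$\sup_i\Es\|u^i(0)\|_2^2<\infty$. Then a subsequence can be realised on one
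probability space so that, almost surely, $(u^i,W^i,\tW^i)$ converges in
$\mathcal X$ and $u^i$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$ for every
$T$. The limit $u$ solves $(E_{n,\infty})$, and the left hand side of
\eqref{moment} is finite for it. If $u^i(0)=P_{m_i}u_0$, then $u$ satisfies
\eqref{moment} and \eqref{energy} as stated in Theorem \ref{thmar}.
\end{lemma}
\begin{proof}
By \eqref{moment} the drifts are bounded in probability in $L^{4/3}(0,T;V')$.
Also $\sum_k(\|L_kv\|_{V'}^2+\|\cP g_k(v)\|_{V'}^2)\le C(1+\|v\|_2^2)$. So the
$u^i$ are bounded in probability in
$$
L^\infty(0,T;H)\cap L^2(0,T;V)\cap C^{1/4}([0,T];V').
$$
This space embeds compactly in $C([0,T];V')\cap L^2(0,T;H)$, so the laws are
tight. Apply Skorohod's theorem, with the norms in
$L^\infty(0,T;H)\cap L^2(0,T;V)$, $T\in\mathbb N$, as additional coordinates.
This gives the stated convergence and bounds. The moment bound for $u$ follows
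from Fatou's lemma.

The independence of the Brownian increments from the past passes to the limit.
So $W$ and $\tW$ are Brownian motions for the filtration generated by
$(u,W,\tW)$. Almost surely $u^i\to u$ weakly in $L^2(0,T;V)$, while
$u^i\to u$, $P_{n_i}u^i\to P_nu$ and $g(u^i)\to g(u)$ strongly in $L^2$. Test the
equation with an eigenfunction $\varphi$, and write
$\la L_ku^i,\varphi\ra=\la u^i,L_k^*\varphi\ra$. Then all the terms converge, and
$u$ solves $(E_{n,\infty})$.

In \eqref{energy}, the integral of $\mathcal R(u^i)$ converges, since each of
its terms contains at most one weakly convergent factor. The stochastic
integrands converge in $L^2(0,T;\ell^2)$, and the dissipation is lower
semi-continuous. Along a subsequence we obtain \eqref{energy} for $s=0$ and
almost every $s$, and for almost every $t>s$. Weak continuity extends it to all
$t\ge s$.
\end{proof}

\begin{lemma}\label{lemsuit}
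If $m_i=\infty$ and $n_i\to\infty$, the limit in Lemma \ref{lemcomp} is suitable.
\end{lemma}
\begin{proof}
Let $B'$ be a ball in $D$, let $0\le\phi\in C_c^\infty(B')$, and let $K$ and
$C_k$ be as in Section 3. We claim that $(C_k):V\to\ell^2(H)$ is compact.

First, $K-\cP\phi$ is compact on $L^2(D)$. Indeed, on $H$ it equals
$\cP S_\phi$. If $v\in H^\perp$, then $v=\nabla\pi$ on $B'$, with $\pi$ of zero
mean, and $Kv-\cP(\phi v)=\cP(\pi\nabla\phi)$. It follows that, up to compact
operators from $V$ to $H$, $KL_kv$ equals $\cP(\phi\,\sigma_k\cdot\nabla v)$.
Next, $Kv=\phi v+S_\phi v$, and $S_\phi$ is compact from $V$ to $H^1$. So, in the
same sense, $L_k^*Kv$ equals $-\cP(\phi\,\sigma_k\cdot\nabla v)$. Hence each
$C_k$ is compact. Finally
$$
\sum_{k>j}\|C_kv\|_2^2\le C\Bigl(\sup_{\overline D}\sum_{k>j}|\sigma_k|^2
+\Bigl\|\sum_{k>j}|\mu_k|^2\Bigr\|_{3/2}\Bigr)\|\nabla v\|_2^2 .
$$
The bracket tends to zero as $j\to\infty$, by Dini's theorem and dominated
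convergence. The claim follows.

By Ehrling's lemma, for every $\delta>0$ the norm of $(C_kv)$ is at most
$\delta\|\nabla v\|_2+C_\delta\|v\|_2$. So $(C_ku^i)\to(C_ku)$ strongly in
$L^2(0,T;\ell^2(H))$, almost surely.

The operator $K$ is symmetric and bounded on $V$, so it extends to $V'$. By
polarisation, It\^o's formula applies to $\frac12\la Ku^i,u^i\ra$. It says that
the right hand side of \eqref{J} vanishes when it is computed for $u^i$, with
$\mathcal B(P_{n_i}u^i,u^i)$ as cubic term. We now let $i\to\infty$ in this
identity.

The cubic term converges in $L^1(0,T)$, by \eqref{S3} and the convergence of
$u^i$ and $P_{n_i}u^i$ in $L^3$. The stochastic integrands are
$\frac12\la C_ku^i,u^i\ra$ and $\la g_k(u^i),Ku^i\ra$. They converge in
$L^2(0,T;\ell^2)$, because $\|u^i(t)-u(t)\|_2$ is bounded and tends to zero in
measure. In $\Lambda(u^i)$ we write
$$
\la\nabla u^i,\nabla Ku^i\ra=\int\phi|\nabla u^i|^2
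+\la\nabla u^i,u^i\otimes\nabla\phi+\nabla S_\phi u^i\ra .
$$
Except for $\int\phi|\nabla u^i|^2$, every term of $\Lambda(u^i)$ is the product
of a weakly and a strongly convergent sequence.

Let $0\le\vartheta\in C_c^\infty(0,\infty)$. Integrate against $\vartheta'$,
which removes the initial terms, and compare with \eqref{J} for $u$. Along a
subsequence, almost surely,
$$
\cD(\vartheta\phi)=-\int\vartheta'\la J,\phi\ra\,dt
=\lim_{i\to\infty}\iint\vartheta\phi\,\bigl(|\nabla u^i|^2-|\nabla u|^2\bigr)\ge0 .
$$
Mollification with product kernels and a partition of unity extend this to all
nonnegative test functions.
\end{proof}

\subsection{The proof of Theorem \ref{thmar}}
For finite $n$ and $m$, $(E_{n,m})$ is a finite dimensional equation whose
coefficients are continuous in $u$. It has a martingale solution starting from
$P_mu_0$, which is global by \eqref{moment}. Lemma \ref{lemcomp}, with $n$ fixed
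and $m\to\infty$, gives a solution of $(E_{n,\infty})$ starting from $u_0$. Now
let $n\to\infty$ and apply Lemmas \ref{lemcomp} and \ref{lemsuit}.\qed

\subsection{The proof of Theorem \ref{thstat}}
Let $u^n$ solve $(E_{n,\infty})$ with $u^n(0)=0$, and let $\nu_n$ be its law on
$\mathcal X$. Take expectations in \eqref{energy}, and use \eqref{diss} and
Poincar\'e's inequality. This gives $\sup_{n,t}\Es\|u^n(t)\|_2^2<\infty$.

Following Krylov and Bogoliubov, set
$\bar\nu_n=\frac1n\int_0^n\Theta_s\nu_n\,ds$. This is the law of a solution of
$(E_{n,\infty})$, obtained by shifting $u^n$ by an independent uniform time. Its
initial second moment is bounded uniformly in $n$. By Lemmas \ref{lemcomp} and
\ref{lemsuit}, a subsequence of $\bar\nu_n$ converges to the law of a martingale
suitable weak solution. The total variation of $\Theta_t\bar\nu_n-\bar\nu_n$ is
at most $2t/n$, so the limit is stationary. The function
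$t\mapsto\Es\int_0^t\|\nabla u\|_2^2$ is finite, nondecreasing and additive,
hence linear.

Now let $u$ be any stationary martingale suitable weak solution. Consider the
set of pairs $(t,\omega)$ such that $\Sigma$ meets $\{t\}\times D$. It is
measurable. Indeed, its complement is described by the condition that each set
$\{t\}\times D_j$, for a compact exhaustion $(D_j)$ of $D$, is covered by
finitely many rational cylinders on which the bounds of Definition \ref{defreg}
hold. By Theorem \ref{thckn}, almost surely the projection of $\Sigma$ on the
time axis is a Lebesgue null set. By Fubini's theorem, the probability that
$\Sigma$ meets $\{t\}\times D$ is zero for almost every $t$. By stationarity,
this probability is the same for all $t>0$.\qed

\end{document}
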